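\documentclass[twoside,reqno]{amsart}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
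\DeclareMathOperator{\Span}{span}

\title[Unique Ergodicity with a Single Brownian Motion]{On Unique Ergodicity for the Navier-Stokes Equations on a Domain Driven by a Single Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On any smooth bounded planar domain we construct a bounded vector field $\sigma_*$ such that the no-slip Navier-Stokes equations, driven by one Brownian motion in the direction $\sigma_*$, are uniquely ergodic and exponentially mixing for every viscosity and every deterministic body force. The same is achieved with two smooth directions. When there is no body force, a single generic smooth direction supported in an arbitrarily small disc suffices.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to find out how little noise is needed to make a two dimensional fluid uniquely ergodic in the presence of a physical boundary. We consider
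\begin{equation}\label{eq:nse}
 du+(u\cdot\nabla u-\nu\Delta u+\nabla\pi)\,dt=f\,dt+\sum_{k=1}^d\sigma_k\,dW^k,\qquad \nabla\cdot u=0,\qquad u_{|\partial\DD}=0,
\end{equation}
on a bounded connected domain $\DD\subset\RR^2$ with smooth boundary. We show that one Brownian motion is enough, acting in a direction which depends only on $\DD$.

Glatt-Holtz, Mattingly and Richards \cite[Proposition 3.1]{GHMR17} proved by asymptotic coupling that \eqref{eq:nse} has a unique invariant measure if the $\sigma_k$ span the first $N$ eigenfunctions of the Stokes operator. Their $N$ grows with $\nu^{-1}$ and with the size of the forces, and they left the hypoelliptic setting open. In the same regime, convergence of transition probabilities was obtained in \cite{KS18} and an exponential rate in \cite{BKS20}. On the torus, four Fourier modes suffice for all $\nu$ by the work of Hairer and Mattingly \cite{HM06,HM08,HM11}, which builds on \cite{MP06}; the corresponding control theory is due to Agrachev and Sarychev \cite{AS06}. Those results rely on the product formulas for trigonometric functions. On a general domain there are no such formulas, and the Lie brackets violate the no-slip condition; see the discussion in \cite{Rod24}. For noise localized in physical space, Shirikyan \cite{Shi15} treated bounded forces. Liu, Xiang and Zhang \cite{LXZ26} recently treated slip boundary conditions, with sufficiently many localized Brownian motions acting through an auxiliary heat equation. They point to direct localized white noise and to the no-slip condition as further problems. We know of no earlier result for \eqref{eq:nse} in which $d$ is finite and independent of $\nu$.

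Our first example is the main result. In Theorem~\ref{thm:one} we construct a bounded divergence free field $\sigma_*$ with the following property. If $\sigma_*$ lies in the span of the $\sigma_k$, then for every $\nu>0$ and every $f\in L^2$ the system \eqref{eq:nse} has a unique invariant measure, which is exponentially mixing and has full support. The $N$ dimensional space of \cite{GHMR17} is thus replaced by a fixed line, and one may take $d=1$. The field $\sigma_*$ is a steady Euler flow made of vortices at infinitely many scales. A forcing of temporal frequency $\omega$ excites those of size $\omega^{-1/2}$, which overlap through diffusion and produce a prescribed Reynolds stress.

The other two examples concern smooth noise. Theorem~\ref{thm:two} gives the same conclusions, for all $\nu$ and $f$, with two fixed $C^\infty$ directions. Theorem~\ref{thm:loc} takes $f=0$ and any nonempty open set $O\subset\DD$. It shows that a single generic $C^\infty$ direction supported in $\overline O$ gives exponential mixing for all $\nu$. In particular it covers white noise that is localized in space and acts directly on a no-slip flow.

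Several of the ideas are borrowed. The passage from dense range of the Malliavin derivative to mixing, by a finite dimensional shift of the noise, is due in the Gaussian case to Lian, Liu and Lu \cite{LLL26,LL26}; see \cite{Shi15,KNS20} for bounded noise. We prove a version of it which is stable under perturbation of the noise, using the weighted distance of \cite{BKS20} and the weak Harris argument of \cite{HMS11}. Extracting brackets from a quadratic variation goes back to \cite{MP06}, and producing forces by fast oscillation to \cite{AS06}. Beauchard and Marbach \cite{BM20} designed scalar-input heat equations in which the temporal frequency of the control selects the direction of a quadratic drift. Combining prescribed Reynolds stresses with Baire's theorem is reminiscent of \cite{DLS09}. What we add is the frequency-resolved bracket identity of Lemma~\ref{lem:qv}, which is valid for no-slip flows and $L^2$ directions, and the three constructions of Section~\ref{sec:ex}.

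Two natural statements are not proved here. We do not obtain a single \emph{smooth} direction that works for all $\nu$ and $f$ at once, although one exists for each given $\nu$ and $f$ (Corollary~\ref{cor:smooth}). Nor do we show that the first $N$ Stokes eigenfunctions suffice with $N$ independent of $\nu$. Our directions come from Baire's theorem, and the rates are not explicit.

Section~\ref{sec:frame} reduces mixing to two qualitative conditions and gives a recipe for checking each. Section~\ref{sec:ex} treats the three examples. The appendix contains the regularity and unique continuation lemmas.

\section{A Framework for Unique Ergodicity on a Domain}\label{sec:frame}

\subsection{Mathematical Preliminaries}

Let $H$ and $V$ be the closures in $L^2$ and $H^1$ of the smooth, compactly supported, divergence free fields, with norms $|\cdot|$ and $\|\cdot\|=|\nabla\cdot|$. Let $P_L$ be the Leray projection and $A$ the Stokes operator, with first eigenvalue $\lambda_1$; see \cite{CF88}. We write $H_\alpha=D(A^\alpha)$, with norm $|\cdot|_\alpha$ and dual $H_{-\alpha}$, so that $V'=H_{-1/2}$. Recall that $H_\alpha\subset H^{2\alpha}$ for $0\le\alpha\le1$, and that $P_L$ maps $H^{2\alpha}$ into $H_\alpha$ for $0\le\alpha<1/4$ \cite{FM70}. We take $f,\sigma_k\in H$, since gradients are absorbed by the pressure. Pairings are extended bilinearly to complex fields.

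Put $S\varphi=\frac12(\nabla\varphi+\nabla\varphi^T)$. For a symmetric matrix field $R\in L^2$ define $\Div R\in V'$ by
\[
 \ip{\Div R}{\varphi}=-\int_\DD R:S\varphi\,dx .
\]
Only the traceless part of $R$ matters, and $\Div$ maps onto $V'$ because $2|S\varphi|^2=\|\varphi\|^2$ on $V$. We use the \emph{symmetric} form $B(a,b)=\Div\frac12(a\otimes b+b\otimes a)$, so that $B(u,u)=P_L(u\cdot\nabla u)$. The embeddings $H^{3/4}\subset L^8$ and $H^{1/4}\subset L^{8/3}$ give
\begin{equation}\label{eq:B}
 |B(a,b)|_{-1/2}\le\|a\|_{L^4}\|b\|_{L^4},\qquad |(S\varphi)a|\le C|a|_{3/8}|\varphi|_{5/8},\qquad |B(a,b)|_{-5/8}\le C|a|_{3/8}|b| .
\end{equation}
For $\omega>0$ let
\[
 K_\omega=i\omega(i\omega+A)^{-1}.
\]
By Giga's resolvent estimate \cite{Gig81} these operators are uniformly bounded on $H\cap L^4$. As $\omega\to\infty$ they converge strongly to the identity on $H$ and on $V$, and hence on $H\cap L^4$.

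We solve \eqref{eq:nse} pathwise on $[0,1]$. The process $z(t)=\sum_k\int_0^te^{-\nu(t-s)A}\sigma_k\,dW^k$ has paths in $C([0,1];H_\alpha)$ for all $\alpha<1/2$. It is a Gaussian element of $Z=C([0,1];H\cap L^4)$ with $\E\|z\|_Z\le C|\sigma|$, where $|\sigma|^2=\sum|\sigma_k|^2$. The difference $v=u-z$ solves
\begin{equation}\label{eq:v}
 v'+\nu Av+B(v+z,v+z)=F,\qquad v(0)=u_0,
\end{equation}
with $F=f$. By the usual energy estimate and the implicit function theorem, \eqref{eq:v} has a unique solution in $\mathcal X=L^2(0,1;V)\cap H^1(0,1;V')$. It depends smoothly on $\nu>0$, $u_0\in H$, $z\in L^4(0,1;H\cap L^4)$ and $F\in L^2(0,1;V')$. The solution and its derivatives are bounded when these data and $\nu^{-1}$ are bounded. We write $\Phi(u_0,z)=v(1)+z(1)$ when $F=f$, and $U(\nu,u_0,F)=v(1)$ when $z=0$.

A bounded sequence in $\mathcal X$ has a subsequence which converges in $L^2(0,1;H)$, and in $H$ at almost every time. Restarting the equation at such a time shows two things. First, $\Phi$ maps the product of a bounded set and a compact set to a precompact set. Second, $J=D_{u_0}\Phi$ is a compact operator.

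Almost surely $u\in L^2(0,1;V)$, and the standard estimate for differences gives
\begin{equation}\label{eq:G}
 |\Phi(\tu_0,z)-\Phi(u_0,z)|\le G|\tu_0-u_0|,\qquad\|J\|\le G,\qquad G=G(u_0,z)=\exp\Big(C_0\int_0^1\|u\|^2ds\Big).
\end{equation}
With $c=\nu\lambda_1/2$, It\^o's formula yields
\[
 e^c|u(1)|^2+\nu\int_0^1e^{cs}\|u\|^2ds\le|u_0|^2+C+M_1,
\]
where $M$ is a martingale with $\langle M\rangle_1\le C\int_0^1e^{cs}\|u\|^2ds$. Now use $\E\exp(\epsilon M_1-\epsilon^2\langle M\rangle_1/2)\le1$ for small $\epsilon$. This gives $\eta>0$ and $p\in(0,1/2)$ such that, with $\cV(u)=e^{\eta|u|^2}$ and $\kappa=e^{-c}<1$,
\begin{equation}\label{eq:mom}
 \E\big[\cV(\Phi(u_0,z))\,G^{2p}\big]\le C\,\cV(u_0)^\kappa .
\end{equation}
We also have $\E|u(t)|^2\le e^{-\nu\lambda_1t}|u_0|^2+C_1$. All of these constants are uniform for bounded $|\sigma|$. The Markov semigroup $P_t$ is Feller and has an invariant measure \cite{GHMR17}, whose second moment is finite by the last bound.

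\subsection{Coupling by Finite Dimensional Shifts}

We call \eqref{eq:nse} \emph{exponentially mixing} if it has a unique invariant measure $\mu$ and there are $C,\gamma>0$ such that, for all $u_0\in H$, $t\ge0$ and bounded Lipschitz $\phi\colon H\to\RR$,
\[
 \Big|P_t\phi(u_0)-\int\phi\,d\mu\Big|\le C(1+|u_0|)\,e^{-\gamma t}\,(\sup|\phi|+\operatorname{Lip}\phi).
\]
For $h\in L^2(0,1;\RR^d)$ let $z_h\in Z$ be obtained from $z$ by replacing $dW$ with $h\,ds$, and put $\cA h=D_z\Phi(u_0,z)z_h$.

\begin{theorem}\label{thm:crit}
Suppose that
\begin{itemize}
\item[(A)] for each $u_0\in H$, the range of $\cA$ is almost surely dense in $H$;
\item[(B)] for all $R,\epsilon>0$ and all large integers $n$, we have $P_n(u_0,\{|u|<\epsilon\})>0$ whenever $|u_0|\le R$.
\end{itemize}
Then \eqref{eq:nse} is exponentially mixing. It remains so if the $\sigma_k$ are perturbed slightly in $H$.
\end{theorem}

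\begin{proof}
Put $\vartheta(u,\tu)=\cV(u)^{1/2}|u-\tu|^p$ and $\dd(u,\tu)=1\wedge\epsilon^{-1}\min\{\vartheta(u,\tu),\vartheta(\tu,u)\}$. Let $\cW_\dd$ be the infimum of the expected cost $\dd$ over all couplings. We first show that, for small $\epsilon\in(0,1)$,
\begin{equation}\label{eq:contr}
 \cW_\dd\big(P_2(u_0,\cdot),P_2(\tu_0,\cdot)\big)\le\tfrac12\dd(u_0,\tu_0)\qquad\text{whenever }\dd(u_0,\tu_0)<1 .
\end{equation}
We may assume that $\dd(u_0,\tu_0)=\epsilon^{-1}\vartheta(u_0,\tu_0)$. Then $r=|u_0-\tu_0|$ satisfies $r^p<\epsilon$. Take independent copies $z_1,z_2$ of $z$, and set $u_i=\Phi(u_{i-1},z_i)$, $G_i=G(u_{i-1},z_i)$ and $\tu_1=\Phi(\tu_0,z_1)$. By \eqref{eq:mom}, the variable $\Theta=\cV(u_2)^{1/2}(G_1G_2)^p$ satisfies $\E\Theta^2\le C\cV(u_0)^\kappa$. So there is an $R$ such that, for $|u_0|\ge R$, driving both solutions by the same noise gives \eqref{eq:contr}.

Now let $|u_0|\le R$, and fix $q\in(0,1)$ such that $(q^p+q)(\E\Theta^2)^{1/2}\le1/8$ for all such $u_0$. Let $(h_i)$ be an orthonormal basis of $L^2(0,1;\RR^d)$, and let $\cA_m$ be the restriction of $\cA$ to $\Span\{h_1,\dots,h_m\}$. Put
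\[
 T_m=\big\|(1+m\cA_m\cA_m^*)^{-1/2}J\big\|,\qquad \ell_m=-m\cA_m^*(1+m\cA_m\cA_m^*)^{-1}J .
\]
The quantity $T_m$ is continuous in $(u_0,z)$ and decreasing in $m$. By (A), $(1+m\cA_m\cA_m^*)^{-1}\to0$ strongly, almost surely. Since $J$ is compact, $T_m\to0$. The functions $\Prb(T_m(\cdot,z)\ge q)$ are upper semicontinuous, so by Dini's theorem they tend to zero uniformly on compact sets. The laws of $u_1$ are tight. Hence there are $M$ and $m$ such that, for all $|u_0|\le R$, the event
\[
 \mathcal G=\{\|z_1\|_Z+\|z_2\|_Z\le M,\ T_m(u_1,z_2)<q\}
\]
has probability at least $1-q^2$. Let $\chi\in[0,1]$ be a Lipschitz function of $\|z_1\|_Z+\|z_2\|_Z$ which equals $1$ below $M$ and $0$ above $M+1$. Define
\[
 \tu_2=\Phi(\tu_1,z_2+z_h),\qquad h=\chi\,\ell_m(u_1,z_2)(\tu_1-u_1).
\]
Where $\chi\ne0$ all data are bounded, and Taylor's formula at $(u_1,z_2)$ gives
\[
 \tu_2-u_2=\big[(1-\chi)J+\chi(1+m\cA_m\cA_m^*)^{-1}J\big](\tu_1-u_1)+O(r^2).
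\]
Together with \eqref{eq:G} this shows that, almost surely, $|\tu_2-u_2|\le\big(G_1G_2(q+\mathbf 1_{\mathcal G^c})+Cr\big)r$. Therefore
\[
 \E\,\vartheta(u_2,\tu_2)\le(1/8+C\epsilon)\,r^p.
\]

Write $z_2=z^\perp+\sum_{i\le m}\xi_iz_{h_i}$, where $\xi$ is a standard Gaussian vector independent of $z^\perp$. Given $z_1$ and $z^\perp$, our shift has the form $\xi\mapsto\xi+g(\xi)$, where the supremum and the Lipschitz constant of $g$ are at most $Cr$. By a change of variables in $\RR^m$, it alters the law of $\xi$ by at most $Cr$ in total variation. So the law of $\tu_2$ is within $Cr$ of $P_2(\tu_0,\cdot)$. The left side of \eqref{eq:contr} is thus at most $\epsilon^{-1}(1/8+C\epsilon)r^p+Cr$, which proves \eqref{eq:contr} for small $\epsilon$.

Next choose a ball about $0$ on which $\dd\le1/2$. The probability of reaching it is lower semicontinuous in the initial condition. By (B) and tightness at time $1$, there are an even $n$ with $e^{-\nu\lambda_1n}\le1/4$ and a $p_0>0$ such that this ball has $P_n(u_0,\cdot)$-measure at least $p_0$ whenever $|u_0|^2\le8C_1$. Put $s=|u_0|^2+|\tu_0|^2$. By \eqref{eq:contr} and the independent coupling, $\cW_\dd(P_n(u_0,\cdot),P_n(\tu_0,\cdot))$ is always at most $\dd$, and it is at most $(1-p_0^2/2)\dd$ if $s\le8C_1$. For the cost $\tilde\dd=\sqrt{\dd\,(1+bs)}$, the Cauchy-Schwarz inequality gives
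\[
 \cW_{\tilde\dd}\big(P_n(u_0,\cdot),P_n(\tu_0,\cdot)\big)^2\le\max\Big\{\frac{1+4bC_1}{1+8bC_1},\ \Big(1-\frac{p_0^2}2\Big)(1+2bC_1)\Big\}\,\tilde\dd(u_0,\tu_0)^2 .
\]
The maximum is less than $1$ for small $b>0$. Since $1\wedge|u_0-\tu_0|\le\tilde\dd\le\sqrt{1+bs}$, iterating from $\mu$ and $P_t(u_0,\cdot)$, $0\le t<n$, gives exponential mixing.

Finally let $\sigma^j\to\sigma$ in $H^d$. The corresponding processes $z^j$ converge to $z$ in probability, so their laws are tight, and all constants and compact sets above can be chosen uniformly in $j$. Conditions (A) and (B) entered only through two strict inequalities on compact sets of initial data, for fixed $m$ and $n$. One is an upper bound for $\Prb(T_m\ge q)$ and the other a lower bound for the probability of an open ball. These probabilities are respectively upper and lower semicontinuous jointly in $(u_0,\sigma)$, so both inequalities persist for large $j$.
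\end{proof}

\subsection{A Recipe for Dense Range}

Let $\varphi\in\mathcal X$ solve the adjoint equation
\begin{equation}\label{eq:adj}
 -\varphi'+\nu A\varphi=2P_L\big((S\varphi)u\big),\qquad\varphi(1)\in H .
\end{equation}
Then $\ip{\cA h}{\varphi(1)}=\sum_k\int_0^1h_k\ip{\sigma_k}{\varphi}\,ds$. Say that $\varphi$ \emph{annihilates} $g$ if $\ip{g}{\varphi(s)}=0$ for all $s\in(0,1)$. To prove (A) it suffices to show that, almost surely, every $\varphi$ which annihilates all the $\sigma_k$ vanishes on $(0,1)$.

For $\Lambda\in\{2\pi2^l:l\ge1\}$ let $I_\Lambda=2\pi\ZZ\cap(\Lambda,2\Lambda]$, and define
\[
 Q^j_\Lambda(g)=\frac1{|I_\Lambda|}\sum_{n\in I_\Lambda}B\big(K_{n/\nu}\sigma_j,\overline{K_{n/\nu}g}\big).
\]

\begin{lemma}\label{lem:qv}
Fix $u_0,g\in H$ and $j\le d$. Almost surely, for every solution $\varphi$ of \eqref{eq:adj} which annihilates $g$ and every $\chi\in C_c^\infty(0,1)$,
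\[
 \Big\langle Q^j_\Lambda(g),\int_0^1\chi\varphi\,ds\Big\rangle=O(\Lambda^{-1/20})\qquad\text{as }\Lambda\to\infty .
\]
\end{lemma}

\begin{proof}
The indices $n,m,k$ range over $2\pi\ZZ$, and hats denote Fourier coefficients on $[0,1]$. Put $r_m=(im+\nu A)^{-1}$ and $\xi^l_m=\int_0^1e^{-ims}dW^l$. The process $z^\circ(s)=z(s)+e^{-\nu sA}(1-e^{-\nu A})^{-1}z(1)$ solves the same equation as $z$ and is periodic. Hence $\hat z^\circ(m)=\sum_l\xi_m^lr_m\sigma_l$. By Lemma~\ref{lem:reg} and \eqref{eq:B},
\[
 \chi\varphi\in H^{3/5}(0,1;H_{5/8}),\qquad \Gamma:=\chi'\varphi-2\chi P_L\big((S\varphi)(u-z^\circ)\big)\in H^{3/5}(0,1;H),
\]
and both functions have compact support in time. Test \eqref{eq:adj} with $\chi(s)e^{-ins}r_{-n}g$. Since $\varphi$ annihilates $g$, we obtain
\[
 \ip{\hat\Gamma(n)}{r_{-n}g}+2\sum_k\big\langle B(\hat z^\circ(n+k),r_{-n}g),\widehat{\chi\varphi}(-k)\big\rangle=0 .
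\]
Multiply by $n^2\overline{\xi^j_n}$ and average over $n\in I_\Lambda$. We have $|r_{-n}g|\le|g|/n$, and $\sum_{n\in I_\Lambda}|\xi^j_n|^2=O(\Lambda)$ by the law of large numbers. So the first term contributes $O(\Lambda^{1/2-3/5})$, and
\begin{equation}\label{eq:X}
 \sum_k\ip{X_k}{\widehat{\chi\varphi}(-k)}=O(\Lambda^{-1/10}),\qquad
 X_k=\frac1{|I_\Lambda|}\sum_{l=1}^d\sum_{n\in I_\Lambda}n^2\,\overline{\xi^j_n}\,\xi^l_{n+k}\,B(r_{n+k}\sigma_l,r_{-n}g).
\end{equation}
The $X_k$ do not depend on $\varphi$ or $\chi$. Moreover $\E X_0=Q^j_\Lambda(g)$, and $\E X_k=0$ for $k\ne0$.

For fixed $k$ and $l$, Wick's formula shows that the variables $\overline{\xi^j_n}\xi^l_{n+k}$ have covariance matrix $\delta_{nn'}+\delta_{jl}\delta_{n+n'+k,0}$, whose norm is at most $2$. By \eqref{eq:B},
\[
 |B(r_m\sigma_l,r_{-n}g)|_{-5/8}\le C(1+|m|)^{-5/8}n^{-1}.
\]
It follows that
\[
 \E\sum_k\frac{|X_k-\E X_k|_{-5/8}^2}{(1+|k|)^{6/5}}\le C\sum_{n\in I_\Lambda}\sum_k\frac1{(1+|k|)^{6/5}(1+|n+k|)^{5/4}}\le C\Lambda^{-1/5}.
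\]
As $\Lambda$ is dyadic, the sum under the expectation is almost surely $O(\Lambda^{-1/10})$. By the Cauchy-Schwarz inequality, replacing $X_k$ by $\E X_k$ in \eqref{eq:X} therefore costs $O(\Lambda^{-1/20})$.
\end{proof}

If $\sigma_j\in V$, then $Q^j_\Lambda(g)\to B(\sigma_j,g)$ in $H_{-5/8}$. Writing $L_\sigma=2B(\sigma,\cdot)$, we obtain the following.

\begin{corollary}\label{cor:br}
Let $\sigma_j\in V$ and $g\in H$. Almost surely, every solution of \eqref{eq:adj} which annihilates $g$ also annihilates $L_{\sigma_j}g$.
\end{corollary}

If $\sigma$ is smooth, $L_\sigma$ preserves $H\cap C^\infty(\overline\DD)$. The corollary can then be iterated, even though the brackets do not vanish on $\partial\DD$.

\subsection{A Recipe for Irreducibility}

\begin{lemma}\label{lem:av}
Let $\nu_n\to\nu>0$, $u_{0,n}\rightharpoonup u_0$ in $H$, $\omega_n\to\infty$ and $t_0<1$. Let $F_n\to F$ weakly in $L^2(0,1;V')$ and strongly in $L^2(t_0,1;V')$. Let $g_n$ be bounded in $C^2([0,1];H\cap L^4)$ and supported in $(0,t_0)$. Suppose that $B(K_{\omega_n}g_n,\overline{K_{\omega_n}g_n})\rightharpoonup e$ in $L^2(0,1;V')$. Then
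\[
 U\big(\nu_n,u_{0,n},F_n-\sqrt2\,\nu_n\omega_n\sin(\nu_n\omega_nt)\,g_n\big)\longrightarrow U(\nu,u_0,F-e)\qquad\text{in }H .
\]
\end{lemma}

\begin{proof}
Put $\Omega_n=\nu_n\omega_n$, $\zeta_n=K_{\omega_n}g_n$, $z_n=\sqrt2\operatorname{Re}(e^{i\Omega_nt}\zeta_n)$ and $y_n=\sqrt2\operatorname{Re}(e^{i\Omega_nt}\zeta_n')$. Then
\[
 z_n'+\nu_nAz_n=-\sqrt2\,\Omega_n\sin(\Omega_nt)\,g_n+y_n .
\]
So the solution on the left side of the claim is $v_n+z_n$, where $v_n$ solves \eqref{eq:v} with data $\nu_n$, $u_{0,n}$, $z_n$ and $F_n-y_n$.

The $\zeta_n$ are bounded in $C^2([0,1];L^4)$. Integration by parts in time shows that $z_n$ and $y_n$ tend weakly to zero in $L^4((0,1)\times\DD)$, and that
\[
 B(z_n,z_n)=B(\zeta_n,\overline{\zeta_n})+\operatorname{Re}\big(e^{2i\Omega_nt}B(\zeta_n,\zeta_n)\big)\rightharpoonup e .
\]
The $v_n$ are bounded in $\mathcal X$, so a subsequence converges strongly in $L^2(0,1;H)$. Then $B(v_n,z_n)\to0$ in distributions, and the limit $v$ is the solution with force $F-e$. Choose $s\in(t_0,1)$ with $v_n(s)\to v(s)$ along a further subsequence. On $(s,1)$ all data converge strongly and $z_n=0$. Hence $v_n(1)\to v(1)$.
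\end{proof}

Given $\nu$, $f$ and the $\sigma_k$, let $\cF$ be the set of $F\in L^2(0,1;V')$ such that $U(\nu,u_0,f+F)\in\supp P_1(u_0,\cdot)$ for every $u_0$. This set is closed. It contains $L^2(0,1;\Span\{\sigma_k\})$, since $\Phi$ is continuous and every $z_h$ lies in the support of the law of $z$. We fix once and for all functions $\chi_l\in C_c^\infty(1-1/l,1)$ with $\int\chi_l^2=1$.

\begin{lemma}\label{lem:supp}
If $\chi_l^2e\in\cF$ for all $l$ and all $e$ in a dense subset of $V'$, then every $P_1(u_0,\cdot)$ has full support. In that case (B) holds, and every invariant measure has full support.
\end{lemma}

\begin{proof}
As $\cF$ is closed, $\chi_l^2e\in\cF$ for all $e\in V$. The functions $z_l(t)=\int_0^te^{-\nu(t-s)A}e\,\chi_l^2\,ds$ tend to zero in $L^4(0,1;L^4)$, while $z_l(1)\to e$. By \eqref{eq:v}, $U(\nu,u_0,f+\chi_l^2e)\to U(\nu,u_0,f)+e$. These limits are dense in $H$.
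\end{proof}

\section{Examples}\label{sec:ex}

\subsection{One Bounded Direction}

A \emph{vortex} is a smooth field $\varrho(|x-x_0|)(x-x_0)^\perp$ supported in a closed disc in $\DD$ centered at $x_0$. Its support may be a union of annuli. A \emph{configuration} is a finite sum $\sigma$ of vortices with disjoint supports such that $\sup|\sigma|\le1$. For a vortex, $\sigma\cdot\nabla\sigma$ is the gradient of a radial function. Hence $B(\sigma,\sigma)=0$ for every configuration. Let $\cS$ be the closure in $H$ of the set of configurations. It is a complete metric space of bounded fields. For $\sigma\in\cS$ we put
\[
 q_\sigma(\omega)=B(K_\omega\sigma,\overline{K_\omega\sigma}).
\]

\subsubsection{A Cell Problem}
Let $\psi\ge0$ be a nonzero smooth radial function supported in the unit disc, and let $\Psi$ be its periodization over the lattice $\Gamma=4\pi\ZZ\times2\pi\ZZ$. For $\tau>0$ let $\Psi_\tau=i\tau(i\tau-\Delta)^{-1}\Psi$. The spatial mean of $\operatorname{Re}(\nabla^\perp\Psi_\tau\otimes\nabla^\perp\overline{\Psi_\tau})$ is
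\[
 \sum_{k\in\frac12\ZZ\times\ZZ}|\hat\Psi(k)|^2\frac{\tau^2}{\tau^2+|k|^4}\,k^\perp\otimes k^\perp .
\]
Since $\hat\Psi(k)$ depends only on $|k|$, the traceless part of this matrix is $s(\tau)\operatorname{diag}(-1,1)$, where
\[
 s(\tau)=\frac12\sum_{k\ne0}|\hat\Psi(k)|^2\frac{\tau^2(k_1^2-k_2^2)}{\tau^2+|k|^4}.
\]
This is a meromorphic function of $\tau^2$, analytic at $0$. It has a pole at $-1/16$, because $(\pm\frac12,0)$ are the only frequencies of length $\frac12$ and $\hat\Psi(\frac12,0)>0$. So $s$ is not identically zero, and it has no zero on some interval $[\tau_0,4\tau_0]$. On this interval the traceless part equals $c(\tau)E$, with $c$ continuous and positive and $E=\pm\operatorname{diag}(1,-1)$ fixed. Every traceless symmetric matrix has the form $b^2\rho E\rho^T$ with $b\ge0$ and $\rho$ a rotation.

\subsubsection{Construction of the Noise}
Let $R\in C_c^\infty(\DD)$ be a traceless symmetric matrix field and let $l,N\ge1$. Let $\mathcal U(R,l,N)$ be the set of $\sigma\in\cS$ with the following two properties.
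\begin{itemize}
\item[(a)] For some $M<\infty$,
\[
 \sup_{\substack{1/N\le\nu\le N\\|u_0|,|f|\le N}}\ \inf_{\|h\|_{L^2(0,1)}\le M}\big|U(\nu,u_0,f+h\sigma)-U(\nu,u_0,f-\chi_l^2\Div R)\big|<1/N .
\]
\item[(b)] For some $\Omega\ge N$ and $\delta\ge\Omega^{-1/100}$,
\[
 \sup_{\tau_0\le\tau\le4\tau_0}\big|\delta^{-2}q_\sigma(\tau\Omega)-c(\tau)\Div R\big|_{-5/8}<1/N .
\]
\end{itemize}
This set is open in $\cS$. Indeed, $U$ is Lipschitz in the force on bounded sets, and $K_\omega\colon H\to L^4$ is bounded locally uniformly in $\omega$.

\begin{lemma}\label{lem:dense}
The set $\mathcal U(R,l,N)$ is dense in $\cS$.
\end{lemma}

\begin{proof}
Fix a configuration $\sigma^0$ and a neighborhood of it. We first cut gaps in $\sigma^0$, and then fill the gaps with small vortices.

Take a smooth $1$-periodic function with values in $[0,1]$ which vanishes on $[0,a]$ and equals $1$ on $[2a,1-a]$. Multiply each vortex of $\sigma^0$, with center $x_i$, by this function of $|x-x_i|/\ell$. The result is a configuration $\sigma^1$ with $|\sigma^1-\sigma^0|\le C\sqrt a$ for all small $\ell$. Fix $a$ so that $\sigma^1$ is well inside the given neighborhood, and put $O_\ell=\DD\setminus\supp\sigma^1$.

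Along a sequence $\ell\to0$, the indicator of $O_\ell$ has a weak-$*$ limit $\varpi\ge a$. Hence $\varpi^{-1}\mathbf 1_{O_\ell}R\rightharpoonup R$ in $L^2$. Approximate this field in $L^2$, to within $\ell$, by a finite sum
\[
 R'=\sum_jb_j^2\,\rho_jE\rho_j^T,
\]
where the $\rho_j$ are constant rotations and the $b_j\in C_c^\infty(O_\ell)$ have disjoint supports. Then $\Div R'\to\Div R$ weakly in $V'$, and so strongly in $H_{-5/8}$. Closed balls of $H$ are weakly compact, and compact in $V'$. Lemma~\ref{lem:av} with $g_n=0$ therefore shows that
\[
 U(\nu,u_0,f-\chi_l^2\Div R')-U(\nu,u_0,f-\chi_l^2\Div R)\to0
\]
uniformly over the parameters in (a). We fix $\ell$ so small that replacing $R$ by $R'$ changes the suprema in (a) and (b) by less than $1/(2N)$.

Now set
\[
 \sigma^\lambda=\sigma^1+\delta w^\lambda,\qquad w^\lambda(x)=\sum_j\ \sum_{y\in\lambda^{-1}\rho_j\Gamma}b_j(y)\,(\nabla^\perp\psi)\big(\lambda(x-y)\big).
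\]
The fields $w^\lambda$ are bounded uniformly in $\lambda$. So we can fix $\delta>0$ such that, for all large $\lambda$, $\sigma^\lambda$ is a configuration in the given neighborhood.

For $\tau\in[\tau_0,4\tau_0]$ consider the compactly supported, divergence free field
\[
 \zeta=\lambda^{-1}\nabla^\perp\sum_jb_j(x)\Psi_\tau(\lambda\rho_j^Tx)=\sum_jb_j(x)\,\rho_j(\nabla^\perp\Psi_\tau)(\lambda\rho_j^Tx)+O(\lambda^{-1}).
\]
It satisfies $(i\tau\lambda^2+A)\zeta=i\tau\lambda^2(w^\lambda+O(\lambda^{-1}))$, with errors in the supremum norm. Since $K_\omega$ is uniformly bounded on $H\cap L^4$,
\[
 K_{\tau\lambda^2}\sigma^\lambda=\sigma^1+\delta\zeta+o(1)\qquad\text{in }L^4 .
\]
The supports of $\sigma^1$ and the $b_j$ are disjoint, and $B(\sigma^1,\sigma^1)=0$. Periodic averaging thus gives
\begin{equation}\label{eq:q}
 q_{\sigma^\lambda}(\tau\lambda^2)\rightharpoonup\delta^2c(\tau)\Div R'\qquad\text{in }V',\text{ uniformly in }\tau,\text{ as }\lambda\to\infty .
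\end{equation}
As $\delta$ is fixed, (b) holds for large $\lambda$ with $\Omega=\lambda^2$.

For (a), apply Lemma~\ref{lem:av} with $\omega=\tau_0\lambda^2$ and $g=(\delta^2c(\tau_0))^{-1/2}\chi_l\sigma^\lambda$. By \eqref{eq:q} we have $e=\chi_l^2\Div R'$. The oscillating force has the form $h\sigma^\lambda$, and for each $\lambda$ the function $h$ is bounded uniformly in $\nu\le N$. The convergence is uniform over the parameters in (a), by the same compactness as before. So (a) also holds for large $\lambda$.
\end{proof}

Let $R$ range over a countable family which is dense in $L^2$ among the traceless symmetric fields. By Baire's theorem there is a field $\sigma_*$ lying in every $\mathcal U(R,l,N)$. It depends only on $\DD$.

\subsubsection{Verification of the Coupling Conditions}
Let $\nu>0$ and $f\in H$, and suppose that $\sigma_*\in\Span\{\sigma_k\}$. After an orthogonal change of the Brownian motions, $\sigma_1$ is a nonzero multiple of $\sigma_*$. Letting $N\to\infty$ in (a) gives $-\chi_l^2\Div R\in\cF$ for all $l$ and all $R$ in our family. So Lemma~\ref{lem:supp} applies.

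Next let $\varphi$ annihilate $\sigma_*$, and put $\bar\varphi=\int\chi\varphi\,ds$. For large $N$ take $\Omega$ and $\delta$ from (b), and choose a dyadic $\Lambda$ with $\Lambda/\nu\in[\tau_0\Omega,2\tau_0\Omega]$. Then $Q^1_\Lambda(\sigma_*)$ is a fixed nonzero multiple of an average of values $q_{\sigma_*}(\tau\Omega)$ with $\tau\in[\tau_0,4\tau_0]$. By Lemma~\ref{lem:qv} and (b),
\[
 (\min c)\,|\ip{\Div R}{\bar\varphi}|\le N^{-1}|\bar\varphi|_{5/8}+O(\Omega^{1/50-1/20}).
\]
Letting $N\to\infty$ and varying $R$ gives $\bar\varphi=0$. As $\chi$ is arbitrary, $\varphi=0$, and (A) holds. Theorem~\ref{thm:crit} now yields our main result.

\begin{theorem}\label{thm:one}
There is a field $\sigma_*\in H\cap L^\infty$, depending only on $\DD$, with the following property. Let $\nu>0$, $d\ge1$ and $f,\sigma_1,\dots,\sigma_d\in H$ be arbitrary, with $\sigma_*\in\Span\{\sigma_1,\dots,\sigma_d\}$. Then \eqref{eq:nse} is exponentially mixing, and its unique invariant measure has full support in $H$.
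\end{theorem}

The last assertion of Theorem~\ref{thm:crit} has the following consequence. Here $P_N$ is the projection onto the first $N$ Stokes eigenfunctions.

\begin{corollary}\label{cor:smooth}
Given $\nu>0$, $f\in H$ and $c\ne0$, the system \eqref{eq:nse} with $d=1$ is exponentially mixing for every $\sigma_1$ in an $H$-neighborhood of $c\sigma_*$. This includes $cP_N\sigma_*$ for all large $N$, and some fields in $C_c^\infty(\DD)$.
\end{corollary}

\subsection{Two Smooth Directions}

For an open set $O\subset\DD$ let $X(O)$ be the closure in $C^\infty(\overline\DD)$ of the divergence free fields with compact support in $O$. It is a Fr\'echet space contained in $V$.

\subsubsection{Wave Packets}
Fix a compact set $\cK\subset\DD$ and a real phase $\theta$ which is smooth near $\cK$, with $\nabla\theta\ne0$. A family of fields in the complexification of $H$, depending on $\lambda\to\infty$, is a \emph{packet of harmonic $j\in\ZZ$ and order $r$} if it has an asymptotic expansion
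\[
 e^{ij\lambda\theta}\big(\lambda^ra_0+\lambda^{r-1}a_1+\cdots\big)\qquad\text{in }C^\infty(\overline\DD).
\]
The amplitudes are smooth, and we require them to be supported in $\cK$ when $j\ne0$. We call $a_0$ the principal amplitude. It is parallel to $\nabla^\perp\theta$ when $j\ne0$.

Suppose that $j\ne0$. Solving order by order, any such series with arbitrary amplitudes supported in $\cK$ can be written as $\nabla\pi_1+\nabla^\perp\pi_2$, where $\pi_1,\pi_2$ are scalar series of the same kind. Since $P_L$ is continuous on $C^\infty(\overline\DD)$, it maps the series to a packet, and it projects $a_0$ onto $\nabla^\perp\theta$. This gives three rules for packets $g,g'$ with harmonics $j,j'$, orders $r,r'$ and principal amplitudes $a_0,a_0'$.
\begin{itemize}
\item[(P1)] $B(g,g')$ is a packet of harmonic $j+j'$ and order $r+r'+1$.
\item[(P2)] If $j+j'=0$, then $B(g,g')$ has order $r+r'$ and principal amplitude $B(a_0,a_0')$.
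\item[(P3)] If $j\ne0$ and $\sigma\in H$ is smooth and fixed, then $L_\sigma g$, of order $r+1$, has principal amplitude $ij(\sigma\cdot\nabla\theta)a_0$.
\end{itemize}
For a real smooth $a$ supported in $\cK$, put
\begin{equation}\label{eq:w}
 w=\lambda^{-1}\nabla^\perp(a\sin\lambda\theta),\qquad R_{\theta,a}=\tfrac12a^2\,\nabla^\perp\theta\otimes\nabla^\perp\theta .
\end{equation}
Then $w$ is a sum of packets of harmonics $\pm1$ and order $0$, each with principal amplitude $\frac12a\nabla^\perp\theta$. The part of $B(w,w)$ of harmonic $0$ has principal amplitude $\Div R_{\theta,a}$. The family $\lambda^{-m}w$ is bounded in $C^m$ and tends to zero in $C^{m-1}$.

\subsubsection{Construction of the Noise}
Cover almost all of $\DD$ by countably many disjoint closed discs. On each disc take a vortex which vanishes only at the center and on the boundary. Summing these with rapidly decreasing coefficients gives $\sigma_1\in X(\DD)$ with $B(\sigma_1,\sigma_1)=0$ and $\sigma_1\ne0$ almost everywhere. We write $L=L_{\sigma_1}$.

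If $\sigma_1(x_0)\cdot\xi=1$, the flow box theorem gives a phase $\theta$ near $x_0$ with $\sigma_1\cdot\nabla\theta=1$ and $\nabla\theta(x_0)=\xi$. For fixed $x_0$ with $\sigma_1(x_0)\ne0$, the traceless parts of the matrices $t^2\xi^\perp\otimes\xi^\perp$ are dense among the traceless symmetric matrices. Using finitely many small disjoint discs and Vitali's covering theorem, we can therefore approximate any continuous traceless symmetric field in $L^2$ by the traceless part of some $R_{\theta,a}$ with $\sigma_1\cdot\nabla\theta=1$ near $\supp a$. Fix a countable family of such pairs $(\theta,a)$ for which the $\Div R_{\theta,a}$ are dense in $V'$.

For each pair and each $N$, consider two conditions on $\sigma\in X(\DD)$. Both are open.
\begin{itemize}
\item[(a)] Some $g\in\Span\{L^k\sigma:k\ge0\}$ has $\|g\|_{L^4}<\|a\nabla\theta\|_{L^4}+1$ and $|B(g,g)-\Div R_{\theta,a}|_{-1}<1/N$.
\item[(b)] Some element of $\Span\{L^iL_\sigma L^k\sigma:i,k\ge0\}$ is within distance less than $1/N$ of $\Div R_{\theta,a}$ in $H$.
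\end{itemize}
We claim that they hold on a dense set. Given $\sigma^0\in X(\DD)$ and $m\ge1$, let $\sigma=\sigma^0+\lambda^{-m}w$, and take a multiple $k$ of $4$ with $k>2m$. By (P3), $w_k=\lambda^{-k}L^kw$ has the same principal amplitudes as $w$. So the field
\[
 g=\lambda^{m-k}L^k\sigma=w_k+\lambda^{m-k}L^k\sigma^0
\]
differs from $a\cos(\lambda\theta)\nabla^\perp\theta$ by $o(1)$ uniformly. This gives (a) for large $\lambda$. Next,
\[
 \lambda^mB(\sigma,g)=B(w,w_k)+\lambda^mB(\sigma^0,w_k)+\lambda^{m-k}B(w,L^k\sigma^0)+\lambda^{2m-k}B(\sigma^0,L^k\sigma^0).
\]
The part of harmonic $0$ has order $0$ and principal amplitude $\Div R_{\theta,a}$. The rest consists of packets of harmonics $\pm1,\pm2$ and order $m+1$. By (P3), the operator
\[
 \Pi=(1+\lambda^{-2}L^2)\big(1+\tfrac14\lambda^{-2}L^2\big)
\]
lowers the order of the latter packets by one. By (P2), it preserves the principal amplitude at harmonic $0$. Hence $\Pi^{m+2}\lambda^mB(\sigma,g)\to\Div R_{\theta,a}$ in $H$, which gives (b). Since $\sigma\to\sigma^0$ in $C^{m-1}$ and $m$ is arbitrary, the claim follows. By Baire's theorem, a residual set of $\sigma_2\in X(\DD)$ satisfies all of these conditions.

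\subsubsection{Verification of the Coupling Conditions}
Let the noise directions be nonzero multiples of $\sigma_1$ and $\sigma_2$. By Corollary~\ref{cor:br} and (b), almost surely any $\varphi$ which annihilates $\sigma_2$ annihilates every $\Div R_{\theta,a}$ in our family. This proves (A).

Put $Y_k=\Span\{\sigma_1,\sigma_2,L\sigma_2,\dots,L^k\sigma_2\}$. We show by induction that $L^2(0,1;Y_k)\subset\cF$, the case $k=0$ being known. Assume this for $k$. Lemma~\ref{lem:av} with $g_n=g$ gives
\begin{equation}\label{eq:sat}
 F-B(g,g)\in\cF\qquad\text{for }F\in L^2(0,1;Y_k),\quad g\in C_c^\infty((0,1);Y_k).
\end{equation}
Given $\tilde g\in C_c^\infty((0,1);Y_k)$, take $g=M\chi\sigma_1-M^{-1}\tilde g$, where $\chi(t)=1$ on the support of $\tilde g$. Then $-B(g,g)=L\tilde g-M^{-2}B(\tilde g,\tilde g)$. Letting $M\to\infty$ gives $F+L\tilde g\in\cF$. Such forces are dense in $L^2(0,1;Y_{k+1})$, which completes the induction.

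The fields $g$ in (a) are bounded in $L^4$, so $B(g,g)\rightharpoonup\Div R_{\theta,a}$ in $V'$ as $N\to\infty$. By \eqref{eq:sat} applied to $\chi_lg$, and Lemma~\ref{lem:av} with $g_n=0$, we get $-\chi_l^2\Div R_{\theta,a}\in\cF$. So Lemma~\ref{lem:supp} applies, and we have proved the following.

\begin{theorem}\label{thm:two}
There is a field $\sigma_1\in X(\DD)$ and a residual set of $\sigma_2\in X(\DD)$ with the following property. For all $\nu>0$, $f\in H$ and $c_1,c_2\ne0$, the system \eqref{eq:nse} with noise $c_1\sigma_1dW^1+c_2\sigma_2dW^2$ is exponentially mixing, and its invariant measure has full support.
\end{theorem}

\subsection{One Smooth Direction with Small Support}

Let $O\subset\DD$ be open and nonempty. We now take $f=0$ and the noise $c\sigma\,dW$, where $c\ne0$ and $\sigma\in X(O)$. The available brackets are $p_k(\sigma)=L_\sigma^k\sigma$. There is no second direction with which to filter out oscillations, so we use the interior regularity of $\varphi$ instead.

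\subsubsection{Construction of the Noise}
Fix a disc $\cB$ with rational center and radius and $\overline\cB\subset O$, a direction $\xi\in\{(1,0),(1,1)\}$, and $N\ge1$. Let $C_*(N,m,M,\cB)$ be the constant of Lemma~\ref{lem:int}. Consider the set of $\sigma\in X(O)$ for which there exist $m\ge2$, $M>\|\sigma\|_{C^m}$, $k\ge0$, $t\in\RR$ and a probability density $\beta\in C_c^\infty(\cB)$ such that
\begin{equation}\label{eq:loc}
 \sup\Big\{\big|\big\langle t\,p_k(\sigma)-\Div(\beta\,\xi^\perp\otimes\xi^\perp),\varphi\big\rangle\big|\ :\ \varphi\in H,\ |\varphi|+\|\varphi\|_{H^{m+3/2}(\cB)}\le C_*(N,m,M,\cB)\Big\}<\frac1N .
\end{equation}
This set is open. We claim that it is dense.

Let $\sigma^0\in X(O)$ and $m\ge2$. After a small perturbation, $\sigma^0\cdot\xi$ does not vanish identically on $\cB$. Take $k\equiv1$ modulo $4$ with $k>2m+1$. Choose $a\in C_c^\infty(\cB)$ so that $\beta=a^2(\sigma^0\cdot\xi)^{k-1}$ has integral $1$. Let $w$ be given by \eqref{eq:w} with $\theta=\xi\cdot x$, and put $\sigma=\sigma^0+\delta w$ with $\delta=\lambda^{-m}$. Fix $M$ exceeding $\|\sigma\|_{C^m}$ for all $\lambda\ge1$.

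Write $p_n(\sigma)=\sum_i\delta^ip_{n,i}$, so that
\[
 p_{0,0}=\sigma^0,\qquad p_{0,1}=w,\qquad p_{n,i}=L_{\sigma^0}p_{n-1,i}+2B(w,p_{n-1,i-1}).
\]
Induction with (P1)--(P3) gives the following facts.
\begin{itemize}
\item Each $p_{n,i}$ is a sum of packets of order $n$, and $p_{n,0}$ does not depend on $\lambda$.
\item For $n\ge1$, $p_{n,1}$ has harmonics $\pm1$ and the same principal amplitudes as $2L_{\sigma^0}^nw$.
\item The field $p_{n,2}$ has harmonics $0,\pm2$. Its part of harmonic $0$ has order $n-1$, with the same principal amplitude as that of $2B(w,p_{n-1,1})$.
\end{itemize}
For $n=k$ this last amplitude is $2\Div(\beta\,\xi^\perp\otimes\xi^\perp)$. Consequently
\[
 \frac{p_k(\sigma)}{2\delta^2\lambda^{k-1}}=\Div(\beta\,\xi^\perp\otimes\xi^\perp)+e+e',\qquad |e|=O\big(\lambda^{2m+1-k}+\lambda^{-1}+\lambda^{1-m}\big).
\]
The three errors in $e$ come from $i=0$, $i=2$ and $i\ge3$. The term $e'$ is a sum of packets of nonzero harmonic and order $m+1$, with amplitudes supported in $\cB$. Hence
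\[
 |\ip{e'}{\varphi}|\le C\lambda^{-1/2}\big(|\varphi|+\|\varphi\|_{H^{m+3/2}(\cB)}\big).
\]
So \eqref{eq:loc} holds for large $\lambda$. As $\sigma\to\sigma^0$ in $C^{m-1}$, the claim follows. By Baire's theorem, a residual set of $\sigma\in X(O)$ satisfies \eqref{eq:loc} for all $\cB$, $\xi$ and $N$.

\subsubsection{Verification of the Coupling Conditions}
Take such a $\sigma$. By Corollary~\ref{cor:br}, almost surely any $\varphi$ which annihilates $\sigma$ annihilates every $p_k(\sigma)$. Fix $s\in(0,1)$. By Lemma~\ref{lem:reg}, the hypothesis of Lemma~\ref{lem:int} holds for all large $N$. So $\varphi(s)$ is smooth in $\DD$ and is admissible in \eqref{eq:loc}. The continuous function $\xi^\perp\cdot(S\varphi(s))\xi^\perp$ thus has arbitrarily small averages with respect to probability densities on $\cB$. As $\cB$ is arbitrary, this function vanishes on $O$. Since $S\varphi$ is traceless, the two choices of $\xi$ give $S\varphi(s)=0$ on $O$. Lemma~\ref{lem:ucp} then gives $\varphi=0$, which proves (A).

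The unforced solution at time $n$ lies in the support of $P_n(u_0,\cdot)$ and has norm at most $e^{-\nu\lambda_1n}|u_0|$. So (B) holds, and we arrive at the following result.

\begin{theorem}\label{thm:loc}
Let $O\subset\DD$ be any nonempty open set. There is a residual set of $\sigma\in X(O)$ such that, for all $\nu>0$ and $c\ne0$, the system \eqref{eq:nse} with $f=0$ and noise $c\sigma\,dW$ is exponentially mixing.
\end{theorem}

\appendix
\section{Regularity and Unique Continuation}

\begin{lemma}\label{lem:reg}
Fix $u_0\in H$. Almost surely, for every solution $\varphi$ of \eqref{eq:adj}, on compact subintervals of $(0,1)$ we have
\[
 u\in L^\infty H_\alpha\ \ (\alpha<\tfrac12),\qquad \varphi\in L^\infty H_\alpha\ \ (\alpha<1),\qquad u-z\in C^\gamma H_{3/8},\quad\varphi\in C^\gamma H_{5/8}\ \ (\gamma<\tfrac58).
\]
\end{lemma}

\begin{proof}
All bounds are local in time. We use a standard consequence of Duhamel's formula: if $y\in L^\infty H$ and $\pm y'+\nu Ay\in L^\infty H_a$, then $y\in C^\gamma H_b$ whenever $0<\gamma<1$ and $\gamma+b<1+a$.

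Let $v=u-z$. Since $|B(u,u)|_{-1/4}\le C|u|_{1/4}\|u\|$, we have
\[
 \frac d{dt}|v|_{1/4}^2\le C\|u\|^2\big(|v|_{1/4}^2+|z|_{1/4}^2\big)+C .
\]
As $u\in L^2V$, Gr\"onwall's lemma gives $u\in L^\infty L^4$. Then $B(u,u)\in L^\infty V'$, and so $u\in L^\infty H_\alpha$ for all $\alpha<1/2$. Now interpolate between the bounds $B\colon H_{1/4}\times H_{1/4}\to H_{-1/2}$ and $B\colon V\times V\to H_{-\epsilon}$. This gives $B(u,u)\in L^\infty H_{-\epsilon}$ for every $\epsilon>0$, and hence the claim about $v$.

For $\varphi$, the bound $|(S\varphi)u|\le C\|u\|_{L^4}\|\varphi\|^{1/2}|A\varphi|^{1/2}$ and the energy estimate in $V$ give $\varphi\in L^\infty V$. The right side of \eqref{eq:adj} then lies in $L^\infty L^r$ for all $r<2$, and so in $L^\infty H_{-\epsilon}$. Thus $\varphi\in L^\infty H_\alpha$ for all $\alpha<1$. Both $S\varphi$ and $u$ now lie in $L^\infty H^r$ for all $r<1$, and so does their product. The right side of \eqref{eq:adj} therefore lies in $L^\infty H_a$ for all $a<1/4$, which gives the last claim.
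\end{proof}

In the next two lemmas $f=0$, and the noise is $c\sigma\,dW$ with $\sigma\in X(\DD)$.

\begin{lemma}\label{lem:int}
For $N\ge1$, $m\ge2$, $M>0$ and a disc $\cB$ with $\overline\cB\subset\DD$, there is a constant $C_*(N,m,M,\cB)$ with the following property. Suppose that $\|\sigma\|_{C^m}\le M$, and that
\[
 \nu+\nu^{-1}+|cW|+\|u\|_{H^{3/4}}+\|\varphi\|_{H^{7/4}}\le N\qquad\text{on }[s-1/N,s+1/N]\subset(0,1).
\]
Then $|\varphi(s)|+\|\varphi(s)\|_{H^{m+3/2}(\cB)}\le C_*$.
\end{lemma}

\begin{proof}
The vorticities $y=\curl(u-cW\sigma)$ and $w=\curl\varphi$ satisfy
\begin{equation}\label{eq:vort}
 (\partial_t-\nu\Delta)y=\nu cW\Delta\curl\sigma-\curl\nabla\cdot(u\otimes u),\qquad(\partial_t+\nu\Delta)w=-2\curl\big((S\varphi)u\big).
\end{equation}
By interior regularity for the heat equation, a right side in $L^\infty_tH^r_{loc}$ gives a solution in $L^\infty_tH^{r+7/4}_{loc}$. The identity $\Delta v=\nabla^\perp\curl v$ for divergence free $v$ gains one more derivative for the velocity. We apply these two estimates on finitely many shrinking cylinders. All constants depend only on $N,m,M,\cB$.

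Initially $u\otimes u\in L^\infty H^{1/2}$, so $u\in L^\infty H^{5/4}_{loc}$. From then on the spaces are algebras. Each step gains $3/4$ of a derivative, until the term $\Delta\curl\sigma\in H^{m-3}$ stops the iteration at $u\in L^\infty H^{m-1/4}_{loc}$. In the same way, the second equation improves $\varphi$ until $(S\varphi)u\in L^\infty H^{m-1/4}_{loc}$. One more step gives $\varphi\in L^\infty H^{m+3/2}_{loc}$. The bound holds at the time $s$ because $\varphi$ is continuous in $H$.
\end{proof}

The proof also shows that all spatial derivatives of $u$ and $\varphi$ are locally bounded in $(0,1)\times\DD$. Our last lemma is a variant of the theorem of Fabre and Lebeau \cite{FL96}, and this smoothness allows a short proof.

\begin{lemma}\label{lem:ucp}
If $S\varphi(s)=0$ on a fixed disc for all $s\in(0,1)$, then $\varphi=0$.
\end{lemma}

\begin{proof}
On the disc, $\varphi(s)$ is a rigid motion $b(s)+b_0(s)x^\perp$, and $b_0$ is constant by \eqref{eq:vort}. Put $\tilde\varphi=\varphi-b(s)-b_0x^\perp$ and $\tilde w=\curl\tilde\varphi$. Then $S\tilde\varphi=S\varphi$, and $2\curl((S\tilde\varphi)u)$ equals $u\cdot\nabla\tilde w$ plus products of $\nabla u$ and $\nabla\tilde\varphi$. So, locally in $(0,1)\times\DD$,
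\begin{equation}\label{eq:ineq}
 |(\partial_s+\nu\Delta)\tilde w|\le C(|\nabla\tilde w|+|\nabla\tilde\varphi|),\qquad|\Delta\tilde\varphi|\le|\nabla\tilde w| .
\end{equation}

Suppose that $\tilde\varphi$ vanishes for $|x-x_0|<r$ at all times, and that the closed disc of radius $r'>r$ about $x_0$ lies in $\DD$. Fix $s_0\in(0,1)$ and put $\psi=r'^2-|x-x_0|^2-M(s-s_0)^2$. Take $M$ so large that $\{\psi\ge0\}$ is compact in $(0,1)\times\DD$. We use the classical Carleman estimates for $\mathcal P=\partial_s+\nu\Delta$ \cite{Yam09} and $\mathcal P=\Delta$ \cite{LRL12}. They state that for a large fixed $\mu$ and all large $\tau$,
\[
 \tau\iint e^{2\tau e^{\mu\psi}}\big(|y|^2+|\nabla y|^2\big)\le C\iint e^{2\tau e^{\mu\psi}}|\mathcal Py|^2
\]
whenever $y$ is supported in $\{\psi>0,\ |x-x_0|>r/2\}$, where $\nabla_x\psi\ne0$.

Apply these estimates to $\chi(\psi)\tilde w$ and $\chi(\psi)\tilde\varphi$ respectively, where $\chi=0$ below $\epsilon$ and $\chi=1$ above $2\epsilon$, and add them. For large $\tau$ the terms coming from \eqref{eq:ineq} are absorbed on the left. The remaining terms are supported in $\{\psi\le2\epsilon\}$. Letting $\tau\to\infty$ and then $\epsilon\to0$ gives $\tilde\varphi=0$ on $\{\psi>0\}$. As $s_0$ is arbitrary, $\tilde\varphi$ vanishes for $|x-x_0|<r'$ at all times.

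Since $\DD$ is connected, a chain of discs gives $\tilde\varphi=0$ on $(0,1)\times\DD$. So $\varphi(s)$ is a rigid motion which vanishes on $\partial\DD$, and is therefore zero.
\end{proof}

\end{document}
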